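# Sparse determinants and selected inversion in nearly quadratic time via low-rank perturbations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be an $n\times n$ real matrix with $m$ nonzero entries and condition number $\kappa$. We show that $\det A$ can be computed to relative error $\varepsilon$ in $\widetilde O(mn\log(\kappa/\varepsilon))$ bit operations. The same time suffices for any $m$ entries of $A^{-1}$, such as its diagonal. For sparse, polynomially conditioned matrices and inverse polynomial accuracy this is $\widetilde O(n^2)$. The best previous bound we know of is the cost of dense matrix multiplication. The main tool is that a few random low-rank perturbations repair the rank deficiency of a suitable integer matrix modulo every prime. Our results extend to eigenvalue counting, the $k$th eigenvalue and Schatten norms, with no assumption on conditioning or gaps, and we give an application to leverage scores. Finally, we show that the exponent $2$ is optimal for the determinant and the diagonal of the inverse under the $k$-cycle hypothesis.

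## 1 Introduction

Black-box linear algebra aims to solve problems about a matrix with $m$ nonzero entries for the price of about $n$ matrix-vector products. Wiedemann [Wie86] achieved this over finite fields for two basic problems: a linear system and a determinant each cost $\widetilde O(mn)$ field operations.

Over the reals, Krylov methods give the same operation count in exact arithmetic, but they may need very long numbers. Peng and Vempala [PV21], with a refinement by Nie [Nie22], were the first to solve sparse systems in fewer bit operations than matrix multiplication. Kelner recently obtained the real analogue of the first half of Wiedemann's theorem.

**Theorem 1.1** ([Kel26]). *A nonsingular $n\times n$ linear system with $m$ nonzero entries and condition number $\kappa$ can be solved to accuracy $\varepsilon$ in $\widetilde O(mn\log(\kappa/\varepsilon))$ bit operations.*

To our knowledge, the second half has remained open. We prove it here, using the low-rank perturbations of Shah and Silwal [SS20].

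### 1.1 Motivation for going beyond linear systems

Many quantities depend on the whole spectrum of a sparse matrix and cannot be read off from a few approximate solves. The likelihood of a Gaussian graphical model involves a determinant, and its marginal variances form the diagonal of an inverse. Electron densities are diagonals of spectral projectors. Locating the $k$th eigenvalue requires counting the eigenvalues below a threshold.

For general sparsity patterns and high accuracy, the best bounds we know for these tasks ignore sparsity and take $n^{\omega+o(1)}$ time [Sto05, DDH07, BGKS23]. The best announced bound on the matrix multiplication exponent is $\omega\le 9/4$ [OAI26]. This leads us to ask whether **these quantities cost no more than one linear system**. We show that the bound of Theorem 1.1 holds for all of them, up to logarithmic factors and without fast matrix multiplication.

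### 1.2 Our results

Our algorithms are randomized and succeed with high probability. The main result is the following.

**Theorem 1.2** (Corollary 3.4 simplified). *Let $A$ be an $n\times n$ real matrix with $m$ nonzero entries, $\|A\|\le1$ and $s_n(A)\ge1/\kappa$. In $\widetilde O(mn\log(\kappa/\varepsilon))$ bit operations one can compute $\det A$ to relative error $\varepsilon$. After this, any entry of $A^{-1}$ can be computed to additive error $\varepsilon$ in $\widetilde O(n\log(\kappa/\varepsilon))$ bit operations.*

The matrix need not be symmetric, and the sign of the determinant is part of the output. The determinant alone needs only $\widetilde O(n\log(\kappa/\varepsilon))$ bits of working memory. Applying the theorem to shifted matrices removes the dependence on $\kappa$ for spectral problems.

**Theorem 1.3** (Theorem 4.1 simplified). *Let $A$ have at most $m$ nonzero entries, where $m\ge n$, and let $\|A\|\le1$. Each of the following can be computed to additive error $\varepsilon$ in $\widetilde O(mn\log^3(1/\varepsilon))$ bit operations:*

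- *the $k$th eigenvalue of $A$, for any given $k$, if $A$ is symmetric;*
- *the sum $\sum_i s_i(A)^p$, for any fixed rational $p>0$. The case $p=1$ is the nuclear norm.*

These bounds improve on the dense ones whenever $m\le n^{\omega-1-\Omega(1)}$. For $m=O(n)$, we show that Theorem 1.2 is conditionally optimal.

**Theorem 1.4** (Theorem 5.1 simplified). *Assume the $k$-cycle hypothesis and let $c>0$. For matrices with $O(n)$ nonzero entries, neither $\det A$ nor $\operatorname{tr}A^{-1}$ can be computed to every inverse polynomial accuracy in time $O(n^{2-c})$.*

### 1.3 Previous techniques and our approach

A determinant is a product of $n$ pivots, and each pivot can be found by solving a linear system. With Theorem 1.1 this costs about $mn^2$, as does finding the diagonal of the inverse one column at a time. Stochastic trace estimators use fewer solves, but their cost is polynomial in $1/\varepsilon$. The block Krylov method of [PV21, Nie22] has exponent $3-1/(\omega-1)$ already for one linear system, which is $11/5$ at $\omega=9/4$.

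We start from Kelner's observation. After a tiny perturbation and a rescaling, $A$ becomes an integer matrix $B$ that is congruent to the identity modulo a large integer. Dixon's lifting [Dix82] then solves systems in $B$ *exactly*, using $O(n)$ products with vectors of short integers.

We combine this with the idea of [SS20]. Shah and Silwal show that a matrix of rank $n-r$ is repaired by a random perturbation $UV^T$ of rank $r$, which adds only $O(nr)$ to the cost of a matrix-vector product. In their proof the perturbation cancels in a Schur complement, so invertibility depends only on two $r\times r$ blocks of $U$ and $V$. This cancellation holds over every field.

We apply it modulo every prime that divides $\det B$, without knowing these primes. The result is a short list of matrices $C_i$, each a low-rank perturbation of $B$, with
$$\gcd(\det B,\det C_1,\dots,\det C_s)=1 .$$
This gives the determinant, because each ratio $\det C_i/\det B$ costs a few solves and the least common denominator of the ratios is $|\det B|$. It also gives the inverse, because a Bézout identity shows that $\operatorname{adj}(B)$ is a product of two thin matrices modulo $\det B$.

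For this to be fast, $B$ must have small corank modulo *all* primes at once. We arrange this with a preliminary random Toeplitz plus diagonal perturbation, which preserves both the congruence and the fast products.

### 1.4 Why would a few linear systems reveal the determinant?

The matrix determinant lemma gives
$$\frac{\det(B+uv^T)}{\det B}=1+v^TB^{-1}u .$$
One exact solve yields this fraction, but only in lowest terms. Take $u=v=(1,1)^T$. For $B=\operatorname{diag}(5,9)$ the fraction is $59/45$, and its denominator is $\det B$.

For $B=\operatorname{diag}(5,5)$ the fraction is $35/25=7/5$, and a factor is lost. The reason is that $B$ has corank two modulo $5$, so it stays singular modulo $5$ after any rank one perturbation. A rank two perturbation recovers the missing factor: $\det(B+I)/\det B=36/25$. Thus the rank we need is the largest corank of $B$ modulo a prime.

### 1.5 Related works

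**Exact linear algebra.** Denominators of solutions have long been used to find large divisors of an integer determinant; see [ABM99]. The closest antecedent of our determinant step is due to Eberly, Giesbrecht and Villard [EGV00]. They use random low-rank additive perturbations to extract invariant factors, and they show that dense random integer matrices have few nontrivial ones.

Writing the adjugate as a modular outer product is an idea of Storjohann [Sto15], and such a formula can be computed in matrix multiplication time [BLS23]. The exact sparse determinant algorithm of [EGG+07] is polynomially slower than quadratic. Our contribution is that every sparse matrix is extremely close to one whose determinant and outer product formula both cost $\widetilde O(mn)$.

**Spectral sums.** Known estimators for log-determinants and Schatten norms have cost polynomial in $1/\varepsilon$, and often in $\kappa$ [BDK+17, UCS17, MNS+18]. Musco, Netrapalli, Sidford, Ubaru and Woodruff [MNS+18] also reduce triangle detection to high-accuracy spectral sums. Section 5 adapts their reduction to longer cycles.

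**Selected inversion.** Methods based on sparse factorization [ET75, LYM+11] are fast when elimination creates little fill. Our bounds do not depend on the sparsity pattern.

### 1.6 Notation

We write $\|\cdot\|$ for the Euclidean and operator norms, $s_1(A)\ge\dots\ge s_n(A)$ for the singular values, and $\operatorname{nnz}$ for the number of nonzero entries. The corank of a square matrix is the dimension of its kernel. Throughout, $m\ge n\ge2$, and $\gamma\in(0,1/2]$ is a failure probability.

The notation $\widetilde O$ hides factors polylogarithmic in $m$, in $1/\gamma$ and in the number of bits of precision. A real input is given by its list of nonzero entries, whose binary expansions we read as far as needed. The bound $\kappa$ is part of the input. A rational number with odd denominator has a well-defined residue modulo any power of two, and this reduction is a ring homomorphism.

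## 2 Preliminaries

We first recall the cost of integer arithmetic.

**Proposition 2.1** ([BZ10, WP03]). *Multiplication, division with remainder and the extended gcd of $b$-bit integers take $\widetilde O(b)$ bit operations. Moreover, let $N>2H^2$, and let $\rho$ be a fraction whose numerator and denominator are at most $H$ in absolute value, with denominator coprime to $N$. Then $\rho$ can be recovered in lowest terms from its residue modulo $N$ in $\widetilde O(\log N)$ bit operations.*

In particular, an $n\times n$ Toeplitz matrix with $O(b)$-bit entries can be applied to a vector with $b$-bit entries in $\widetilde O(nb)$ bit operations, by packing the convolution into one integer product.

The next lemma is Dixon's lifting in the special case used by Kelner.

**Lemma 2.2** ([Dix82, Kel26]). *Let $P=2^L\ge\max\{16,n\}$. Let $C$ be an $n\times n$ integer matrix with $C\equiv I\pmod P$ and $\|C\|\le P^{16}$. Suppose $C$ can be applied to vectors of $L$-bit integers in $\widetilde O(mL)$ bit operations. For an integer vector $b$ with $\|b\|\le P$, the $K$ base-$P$ digit vectors of $C^{-1}b \bmod P^K$ can be generated in order, in $\widetilde O(KmL)$ bit operations. Only $O(nL)$ bits are kept between steps.*

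*Proof.* Set $r_0=b$. Given $r_j$, let $x_j\in\{0,\dots,P-1\}^n$ be its residue modulo $P$, and set
$$r_{j+1}=(r_j-Cx_j)/P .$$
This is an integer vector because $C\equiv I\pmod P$. By induction,
$$b=C\sum_{j<K}P^jx_j+P^Kr_K .$$
Since $\det C$ is odd, $C^{-1}b\equiv\sum_{j<K}P^jx_j\pmod{P^K}$. Finally, $\|r_{j+1}\|\le\|r_j\|/P+\sqrt n\,P^{16}$, so $\|r_j\|\le P^{17}$ for all $j$. ∎

We also need two standard anti-concentration facts. The first is due to Odlyzko [Odl88], and the second is a form of the Schwartz–Zippel lemma.

**Lemma 2.3.** *Let $\mathbb F$ be a field.*

1. *A uniform vector in $\{0,1\}^n$ lies in a given subspace of $\mathbb F^n$ of codimension $j$ with probability at most $2^{-j}$.*
2. *Let $f$ be a nonzero polynomial over $\mathbb F$ in $\ell$ variables, of degree at most one in each. Suppose the variables are independent and each takes any given value with probability at most $\theta$. Then $\mathbb P(f=0)\le \ell\theta$.*

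*Proof.* For the first claim, some $n-j$ coordinates determine a vector of the subspace. So the subspace contains at most $2^{n-j}$ points of $\{0,1\}^n$.

For the second claim, write $f=x_\ell f_1+f_0$ and use induction on $\ell$. If $f_1$ is the zero polynomial, apply the induction hypothesis to $f_0$. Otherwise $f_1$ vanishes with probability at most $(\ell-1)\theta$, and when it does not vanish, only one value of $x_\ell$ is a root. ∎

Lastly, we recall the error bound for the trapezoidal rule.

**Proposition 2.4** ([TW14, Theorem 5.1]). *Let $w$ be analytic in the strip $|\operatorname{Im}u|<a$ and tend to zero uniformly as $|u|\to\infty$ there. Suppose that $\int_{\mathbb R}|w(u+ib)|\,du\le M$ for all $|b|<a$. Then for every $h>0$,*
$$\Big|h\sum_{j\in\mathbb Z}w(jh)-\int_{\mathbb R}w(u)\,du\Big|\le\frac{2M}{e^{2\pi a/h}-1}.$$

## 3 Proof of main theorems

In this section we prove an exact statement about a nearby matrix, from which Theorem 1.2 follows.

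**Theorem 3.1.** *Let $A$ be an $n\times n$ integer matrix and let $P=2^L\ge\max\{16,n,\|A\|,1/\gamma\}$. Suppose that $A$ and $A^T$ can be applied to vectors of $L$-bit integers in $\widetilde O(mL)$ bit operations. There is a randomized algorithm that runs in $\widetilde O(mnL)$ bit operations and draws a rational matrix $E$ with $\|E\|\le1/P$. With probability at least $1-\gamma$, both of the following hold.*

**(a)** *The algorithm outputs $\det(A+E)$ exactly. This part uses $\widetilde O(nL)$ bits of memory beyond what the products with $A$ require.*

**(b)** *If $s_n(A+E)\ge1/P$, the algorithm also builds a table with the following property. For all integer vectors $u,v$ of norm at most $P$, the number $u^T(A+E)^{-1}v$ can be computed exactly from the table in $\widetilde O((\operatorname{nnz}(u)+\operatorname{nnz}(v))\,nL)$ bit operations.*

We first define the perturbation. We then prove that low-rank noise repairs a small corank over any field, and that our matrix has small corank modulo every prime. The theorem follows by combining these two facts with lifting.

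Let $R=P^{10}$. Draw $t_{1-n},\dots,t_{n-1}$ and $d_1,\dots,d_n$ independently and uniformly from $\{0,\dots,R-1\}$. Let $T=(t_{i-j})_{i,j}$ and $D=\operatorname{diag}(d_1,\dots,d_n)$, and put
$$B=I+P\,(P^{13}A+T+D),\qquad E=P^{-13}(T+D+I/P). \tag{1}$$
Since $\|T+D\|\le(n+1)R$, we have $\|E\|\le2/P^2\le 1/P$. Moreover,
$$B=P^{14}(A+E),\qquad B\equiv I\pmod P,\qquad\|B\|\le2P^{15}. \tag{2}$$

Set $H=P^{16n}$. Every minor of an $n\times n$ matrix of norm at most $P^{16}$ is at most $H$ in absolute value. A nonzero integer of that size has at most $16nL$ prime divisors.

The first lemma is the Schur complement argument of [SS20], carried out over an arbitrary field. Shah and Silwal observe that discrete factors can fail with constant probability. That is harmless here, because we can repeat the experiment.

**Lemma 3.2.** *Let $M\in\mathbb F^{n\times n}$ have corank $r\ge1$, and let $c\in\mathbb F$ be nonzero. Let $U,V$ be independent and uniform in $\{0,1\}^{n\times r}$. Then $M+cUV^T$ is invertible with probability at least $1/16$.*

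*Proof.* Choose invertible $G,G'$ with $GMG'=\operatorname{diag}(0_r,I_{n-r})$. Let $U_1,V_1$ consist of the first $r$ rows of $GU$ and $G'^TV$, and let $U_2,V_2$ consist of the remaining rows. Then
$$G(M+cUV^T)G'=\begin{bmatrix}cU_1V_1^T&cU_1V_2^T\\ cU_2V_1^T&I+cU_2V_2^T\end{bmatrix}.$$
Suppose $U_1$ and $V_1$ are invertible. Then so is the top left block, and its Schur complement is
$$I+cU_2V_2^T-cU_2V_1^T(U_1V_1^T)^{-1}U_1V_2^T=I .$$
Hence the whole matrix is invertible.

The first $r$ rows of $G$ define a surjection $\mathbb F^n\to\mathbb F^r$. Suppose the first $j-1$ columns of $U_1$ are linearly independent. The $j$th column lies in their span exactly when the $j$th column of $U$ lies in a certain subspace of codimension $r-j+1$. By Lemma 2.3, $U_1$ is invertible with probability at least $\prod_{i\ge1}(1-2^{-i})>1/4$. The same holds independently for $V_1$. ∎

**Lemma 3.3.** *Let $k=\lceil\log_2(4/\gamma)\rceil$. With probability at least $1-\gamma/2$, the matrix $B$ has corank at most $k$ modulo every prime.*

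*Proof.* Modulo $2$ we have $B=I$. We use $T$ for the small odd primes and $D$ for the large ones. Each $t_i$ and each $d_i$ takes any given residue modulo $q$ with probability at most $1/q+1/R$.

*Odd primes $q\le R/n$.* Condition on $D$ and fix a nonzero $v\in\mathbb F_q^n$. Since $P$ is invertible modulo $q$, the equation $Bv=0$ has the form $Tv=w$ for a fixed $w$. Let $j_0$ be the first index with $v_{j_0}\ne0$. Then
$$(Tv)_i=t_{i-j_0}v_{j_0}+\sum_{j>j_0}t_{i-j}v_j .$$
Reveal the variables $t$ in increasing order of index. The $i$th equation prescribes the residue of $t_{i-j_0}$ in terms of earlier variables. Therefore
$$\mathbb P(Bv=0)\le(1/q+1/R)^n\le q^{-n}(1+1/n)^n\le e\,q^{-n}.$$
So the expected number of nonzero kernel vectors is at most $e$.

A corank above $k$ gives at least $q^{k+1}-1$ such vectors. As $k\ge3$, Markov's inequality bounds its probability by $e/(q^{k+1}-1)\le3q^{-k-1}$. The sum of these bounds over $q\ge3$ is at most
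$$3\int_2^\infty x^{-k-1}\,dx\le2^{-k}\le\gamma/4 .$$

*Primes $q>R/n$.* There are too many of these for a direct union bound. As in the Ekedahl sieve (see [Poo03]), we let part of the randomness select a short list of candidate primes.

Condition on $T$. Let $\Delta_j$ be the leading $j\times j$ principal minor of $B$, with $\Delta_0=1$. It depends only on $d_1,\dots,d_j$, and it is nonzero because it is odd. Let $M_j$ be the minor of $B$ obtained by deleting row $j$ and column $j$.

Suppose $B$ has corank at least two modulo $q$. Then $q$ divides $\Delta_n$ and every $M_j$. Taking the least $j$ with $q\mid\Delta_j$, we obtain
$$q\mid\Delta_j,\qquad q\nmid\Delta_{j-1},\qquad q\mid M_j . \tag{3}$$
Here $j<n$, because $M_n=\Delta_{n-1}$.

Now fix $j<n$ and condition on $d_1,\dots,d_j$. At most $16nL$ primes $q>R/n$ satisfy the first two conditions in (3). Fix one of them. The minor $M_j$ is a polynomial in $d_{j+1},\dots,d_n$ of degree at most one in each variable. Its coefficient of $d_{j+1}\cdots d_n$ is $P^{n-j}\Delta_{j-1}$, which is nonzero modulo $q$. Lemma 2.3 with $\theta=2n/R$ gives $\mathbb P(q\mid M_j)\le2n^2/R$.

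Summing over $j$ and the candidate primes, the probability that some large prime has corank at least two is at most
$$n\cdot16nL\cdot\frac{2n^2}{R}\le\frac{32}{P^5}\le\frac\gamma4 .$$
Adding the two cases proves the lemma. ∎

We can now prove the theorem.

*Proof of Theorem 3.1.* Write $\Delta=\det B$, so that $\Delta\equiv1\pmod P$. Let $k$ be as in Lemma 3.3 and let $h=\lceil16\ln(32nL/\gamma)\rceil$. For each $r=1,\dots,\min\{k,n\}$, draw $h$ independent pairs of uniform matrices in $\{0,1\}^{n\times r}$. List all the pairs as $(U_i,V_i)$ for $1\le i\le s$, where $s\le kh$, and put
$$C_i=B+P\,U_iV_i^T,\qquad\delta_i=\det C_i .$$

We have $C_i\equiv I\pmod P$ and $\|C_i\|\le2P^{15}+P^3\le P^{16}$. A product with $B$, $C_i$ or $C_i^T$ consists of products with $A$ or $A^T$, a Toeplitz matrix, a diagonal matrix and two thin factors. It therefore costs $\widetilde O(mL)$, and Lemma 2.2 applies to all these matrices. We use it with $K=32n+1$, so that $P^K>2H^2$. There will be at most $2k^2h=\widetilde O(1)$ right-hand sides, for a total cost of $\widetilde O(mnL)$.

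*Step 1: the determinants are coprime.* Condition on a matrix $B$ that satisfies the conclusion of Lemma 3.3. Let $q$ be a prime divisor of $\Delta$. Then $q$ is odd, and $B$ has some corank $r$ with $1\le r\le\min\{k,n\}$ modulo $q$.

Apply Lemma 3.2 over $\mathbb F_q$ to the $h$ pairs with $r$ columns. The probability that $q$ divides every $\delta_i$ is at most $(15/16)^h\le\gamma/(32nL)$. There are at most $16nL$ choices of $q$. So with overall probability at least $1-\gamma$,
$$\gcd(\Delta,\delta_1,\dots,\delta_s)=1 . \tag{4}$$
Assume (4) from now on. The rest of the algorithm is deterministic.

*Step 2: the determinant.* By the matrix determinant lemma,
$$\rho_i:=\frac{\delta_i}{\Delta}=\det\big(I+P\,V_i^TB^{-1}U_i\big).$$
Lemma 2.2 gives the matrix on the right modulo $P^K$. It has order at most $k$ and is congruent to $I$ modulo $P$. Gaussian elimination modulo $P^K$ therefore meets only odd pivots, and it finds $\rho_i\bmod P^K$ in $\widetilde O(nL)$ bit operations. Since $|\delta_i|,|\Delta|\le H$, Proposition 2.1 recovers $\rho_i$ in lowest terms.

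The denominator of $\rho_i$ is $|\Delta|/\gcd(\Delta,\delta_i)$. By (4), the least common multiple of these denominators is $|\Delta|$. The congruence $\Delta\equiv1\pmod4$ determines the sign. We output $\det(A+E)=\Delta/P^{14n}$.

In this step we need to keep only the products $V_i^Tx_j$, and not the digit vectors $x_j$ themselves. The memory used is thus $\widetilde O(nL)$. This proves (a).

*Step 3: the adjugate modulo $\Delta$.* We now know each $\delta_i=\rho_i\Delta$. By (4), repeated extended gcds give integers $0\le\alpha_i<|\Delta|$ with
$$\sum_i\alpha_i\delta_i\equiv1\pmod\Delta .$$
Consider the integer matrices
$$X_i=\operatorname{adj}(B)U_i=\Delta B^{-1}U_i,\qquad Y_i=\operatorname{adj}(C_i)^TV_i=\delta_i\,(C_i^T)^{-1}V_i .$$
Lemma 2.2 gives their residues modulo $P^K$, after $\widetilde O(n)$ further multiplications of $O(nL)$-bit integers. Their entries are at most $nH<P^K/2$ in absolute value, so the residues determine them. The table consists of $\Delta$ and all the $\alpha_i,X_i,Y_i$.

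Multiply the identity $B^{-1}C_i=I+PB^{-1}U_iV_i^T$ on the right by $\Delta\operatorname{adj}(C_i)$. This gives
$$\delta_i\operatorname{adj}(B)=\Delta\operatorname{adj}(C_i)+P\,X_iY_i^T .$$
Summing with weights $\alpha_i$ yields
$$\operatorname{adj}(B)\equiv P\sum_{i=1}^s\alpha_iX_iY_i^T\pmod\Delta . \tag{5}$$

*Step 4: answering a query.* Suppose $s_n(A+E)\ge1/P$. By (2), $\|B^{-1}\|\le P^{-13}$. For $\|u\|,\|v\|\le P$, the integer $z=u^T\operatorname{adj}(B)v$ therefore satisfies $|z|\le P^{-11}|\Delta|<|\Delta|/2$. So $z$ is determined by its residue modulo $\Delta$, and (5) gives
$$z\equiv P\sum_i\alpha_i\,(u^TX_i)(Y_i^Tv)\pmod\Delta .$$
Evaluating this takes $\widetilde O(\operatorname{nnz}(u)+\operatorname{nnz}(v))$ operations on $O(nL)$-bit integers. We return $u^T(A+E)^{-1}v=P^{14}z/\Delta$. This proves (b). ∎

Passing to real matrices requires only rounding.

**Corollary 3.4.** *Let $A\in\mathbb R^{n\times n}$ have at most $m$ nonzero entries, with $\|A\|\le1$ and $s_n(A)\ge1/\kappa$. Let $\varepsilon\in(0,1/2]$. There is an algorithm using $\widetilde O(mn\log(\kappa/\varepsilon))$ bit operations that, with probability at least $1-\gamma$, does both of the following.*

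- *It outputs $\det A$ with relative error at most $\varepsilon$.*
- *It builds a table from which each entry of $A^{-1}$ can be found, with additive error at most $\varepsilon$, in $\widetilde O(n\log(\kappa/\varepsilon))$ bit operations.*

*Proof.* Let $b=\lceil\log_2(16n^2\kappa^2/\varepsilon)\rceil$. Replace each nonzero entry of $2^bA$ by an integer within distance one, and call the result $A'$. Apply Theorem 3.1 to $A'$ with $L=O(b+\log(1/\gamma))$, and set $\widetilde A=2^{-b}(A'+E)$. Then
$$\|\widetilde A-A\|\le(n+1)2^{-b}\le\frac{\varepsilon}{8n\kappa^2}.$$

Every eigenvalue of $A^{-1}\widetilde A$ is within $\varepsilon/(8n)$ of $1$. Hence
$$|\det\widetilde A/\det A-1|\le e^{\varepsilon/8}-1\le\varepsilon/4 .$$
Also $s_n(\widetilde A)\ge1/(2\kappa)$. Thus $s_n(A'+E)\ge1$ and part (b) applies. Finally,
$$\|\widetilde A^{-1}-A^{-1}\|\le2\kappa^2\|\widetilde A-A\|\le\varepsilon/4 .$$
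We output the exact answers for $\widetilde A$, rounded to the required precision. ∎

**Remark 3.5.** Theorem 3.1(a) makes no assumption on conditioning: it returns the determinant of a matrix within $2^{-L}$ of $A$. The condition number enters only when this backward error is converted into a relative error.

**Remark 3.6.** The derivative of $\log|\det A|$ with respect to $A_{ij}$ is $(A^{-1})_{ji}$. So the gradient with respect to all $m$ nonzero entries is obtained within the same time bound as the determinant.

### 3.1 Diagonal perturbations

One might hope to use only the diagonal part of (1), which would keep $B$ sparse. The next lemma shows that low-rank perturbations then lose an exponentially large factor of the determinant.

**Lemma 3.7.** *Let $A$ be diagonal, and define $B$ by (1) with $T=0$. With probability $1-e^{-\Omega(n)}$, the following holds. For every $r\le n/4$ and all integer $n\times r$ matrices $U,V$, the number $3^{\lceil n/4\rceil-r}$ divides both $\det B$ and $\det(B+UV^T)$.*

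*Proof.* The diagonal entries of $B$ are independent, and each is divisible by $3$ with probability at least $1/3-1/R$. By Hoeffding's inequality, $B$ has corank at least $n/4$ modulo $3$ with probability $1-e^{-\Omega(n)}$. Adding $UV^T$ lowers the corank by at most $r$. By the Smith normal form, an integer matrix of corank $c$ modulo $3$ has determinant divisible by $3^c$. ∎

### 3.2 Application to leverage scores

Let $F\in\mathbb R^{N\times n}$ have rows $f_i^T$. Its leverage scores are $\tau_i=f_i^T(F^TF)^{-1}f_i$. The usual way to compute them to high accuracy inverts $F^TF$ and costs about $mn+n^\omega$. Since Theorem 3.1 uses only matrix-vector products, we can drop the second term.

**Corollary 3.8.** *Suppose $F$ has $m$ nonzero entries, $\|F\|\le1$ and $s_n(F)\ge1/\kappa$. With probability at least $1-\gamma$, the leverage scores of all nonzero rows can be computed to additive error $\varepsilon\le1/2$ in $\widetilde O(mn\log(\kappa/\varepsilon))$ bit operations.*

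*Proof.* Let $b$ be the least integer with $\eta:=\sqrt m\,2^{-b}\le\varepsilon/(28\kappa^4)$. Round the nonzero entries of $2^bF$ to get an integer matrix $F'$ with rows $f_i'^T$, so that $\|2^{-b}F'-F\|\le\eta$. Apply Theorem 3.1 to $F'^TF'$, kept in factored form, with $L=2b+2+\lceil\log_2(1/\gamma)\rceil$.

The matrix $G=2^{-2b}(F'^TF'+E)$ is within $4\eta$ of $F^TF$. Hence $\|G^{-1}\|\le2\kappa^2$, so part (b) applies, and $\|G^{-1}-(F^TF)^{-1}\|\le8\kappa^4\eta$. The query $u=v=f_i'$ returns $\tau_i$ with error at most $6\kappa^2\eta+8\kappa^4\eta\le\varepsilon/2$. Together the queries cost $\widetilde O(mnL)$. ∎

## 4 Spectral problems beyond the determinant

We now turn to problems in which $A$ may be singular or have clustered eigenvalues.

**Theorem 4.1.** *Let $A\in\mathbb R^{n\times n}$ have at most $m$ nonzero entries and $\|A\|\le1$. Let $\delta,\varepsilon\in(0,1/2]$ and $x\in[-1,1]$. In (a)–(c), assume that $A$ is symmetric with eigenvalues $\lambda_1\le\dots\le\lambda_n$. Each of the following can be computed with probability at least $1-\gamma$.*

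**(a)** *An integer $\nu$ with $\#\{i:\lambda_i\le x-\delta\}\le\nu\le\#\{i:\lambda_i<x+\delta\}$, in $\widetilde O(mn\log^2(1/\delta))$ bit operations.*

**(b)** *Any given $\lambda_k$ to additive error $\varepsilon$, in $\widetilde O(mn\log^3(1/\varepsilon))$ bit operations.*

**(c)** *Any $m$ entries of the spectral projector for $(-\infty,x)$ to additive error $\varepsilon$, in $\widetilde O(mn\log^3(1/(\delta\varepsilon)))$ bit operations, provided that no eigenvalue is within $\delta$ of $x$.*

**(d)** *For any $A$ and any fixed rational $p>0$, the sum $\sum_is_i(A)^p$ to additive error $\varepsilon$, in $\widetilde O(mn\log^3(1/\varepsilon))$ bit operations.*

The proof reduces each task to selected entries of a few inverses. We begin with a standard rational approximation of fractional powers.

**Lemma 4.2.** *Fix $\theta\in(0,1)$, and let $\delta,\xi\in(0,1/2]$. There is a function*
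$$r(y)=\sum_{|j|\le J}\frac{w_j}{y+z_j},\qquad J=O\Big(\log\frac1{\delta\xi}\,\log\frac1\xi\Big),$$
*where $w_j,z_j>0$ and $w_j,z_j,1/z_j\le(\delta\xi)^{-O(1)}$, such that*
$$r(y)\le(1+\xi)y^{\theta-1}\ \text{ for all }y>0,\qquad r(y)\ge(1-\xi)y^{\theta-1}\ \text{ for }\delta^2\le y\le4 .$$

*Proof.* For $y>0$, the function
$$w(u)=\frac{\sin\pi\theta}{\pi}\cdot\frac{e^{\theta u}}{y+e^u}$$
has integral $y^{\theta-1}$ over $\mathbb R$. For real $u$ and $|b|<\pi/2$ we have $|y+e^{u+ib}|\ge(y+e^u)/\sqrt2$. So Proposition 2.4 applies with $a=\pi/2$ and $M=\sqrt2\,y^{\theta-1}$. With $h=\pi^2/\ln(8/\xi)$, the infinite trapezoidal sum has relative error at most $\xi/2$.

Let $z_j=e^{jh}$ and $w_j=h\,e^{\theta jh}\sin(\pi\theta)/\pi$, and keep the terms with $|j|\le J$. All terms are positive, so the upper bound follows. For $y\ge\delta^2$, the discarded terms sum to at most
$$\frac{e^{-(1-\theta)Jh}}{1-\theta}+\frac{e^{-\theta Jh}}{\theta\,\delta^2}.$$
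This is at most $\xi/8$ for a suitable $J$ with $Jh=O(\log(1/(\delta\xi)))$. Since $y^{\theta-1}\ge1/4$ for $y\le4$, the lower bound follows. ∎

For rational $\theta$, the numbers $w_j$ and $z_j$ can be evaluated in time nearly linear in the precision [BZ10].

**Lemma 4.3.** *Let $M\in\mathbb R^{n\times n}$ have $O(m)$ nonzero entries and $\|M\|\le2$. With $z_j$ as above, put $Z_j=M^T(MM^T+z_jI)^{-1}$. Fix $a\ge1$. Any $O(m)$ entries of each $Z_j$ can be computed to additive error $(\delta\xi)^a$, with probability at least $1-\gamma$, in a total of*
$$\widetilde O\Big(mn\log^2\frac1{\delta\xi}\,\log\frac1\xi\Big)$$
*bit operations.*

*Proof.* Let $\eta=\sqrt{z_j}$ and
$$S=\begin{bmatrix}M&\eta I\\-\eta I&M^T\end{bmatrix},\qquad\text{so that}\qquad SS^T=\begin{bmatrix}MM^T+z_jI&0\\0&M^TM+z_jI\end{bmatrix}.$$
The matrix $S$ has $O(m)$ nonzero entries, and its singular values lie in $[\eta,2+\eta]$. The top left block of $S^{-1}=S^T(SS^T)^{-1}$ is $Z_j$.

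Apply Corollary 3.4 to $S/(2+\eta)$ with failure probability $\gamma/(2J+1)$. Both the condition number and the required inverse accuracy are $(\delta\xi)^{-O(1)}$. Summing the cost over $j$ gives the claim. ∎

*Proof of Theorem 4.1.* For (a)–(c), take $\theta=1/2$ and $M=A-xI$, and put $\varphi(\lambda)=\lambda\,r(\lambda^2)$. Then $\varphi(M)=\sum_jw_jZ_j$. By Lemma 4.2, $|\varphi|\le1+\xi$ everywhere, and $|\varphi(\lambda)-\operatorname{sign}\lambda|\le\xi$ for $\delta\le|\lambda|\le2$. Define $\Pi=(I-\varphi(M))/2$. Lemma 4.3, with $a$ large enough, gives any $m$ entries of $\Pi$ to additive error $\xi/2$.

(a) Take $\xi=1/(4n)$. The eigenvalue of $\Pi$ corresponding to $\lambda_i$ lies in $[-\xi/2,1+\xi/2]$. It is at least $1-\xi/2$ if $\lambda_i\le x-\delta$, and at most $\xi/2$ if $\lambda_i\ge x+\delta$. Hence
$$\#\{i:\lambda_i\le x-\delta\}-\tfrac18\ \le\ \operatorname{tr}\Pi\ \le\ \#\{i:\lambda_i<x+\delta\}+\tfrac18 .$$
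The computed diagonal gives $\operatorname{tr}\Pi$ within $1/8$. Let $\nu$ be the nearest integer to the computed value.

(b) Maintain an interval containing $\lambda_k$, starting from $[-1,1]$. Apply (a) with $x$ its midpoint and $\delta$ a quarter of its length. If $\nu\ge k$ then $\lambda_k<x+\delta$, and otherwise $\lambda_k>x-\delta$. In both cases the length shrinks by a factor $3/4$. We stop after $O(\log(1/\varepsilon))$ rounds, dividing the failure probability equally among them.

(c) Take $\xi=\varepsilon$. By the gap assumption, $\Pi$ is within $\xi/2$ of the spectral projector in operator norm. So the computed entries have error at most $\varepsilon$.

(d) Write $p/2=g+\theta$, where $g\ge0$ is an integer and $0\le\theta<1$. For $1\le i\le g$, the trace of $(AA^T)^i$ can be found to $b$ bits in $\widetilde O(mnb)$ bit operations, by applying a rounded copy of this product to each basis vector. This settles the case $\theta=0$.

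Otherwise take $M=A$, $\xi=\varepsilon/(2n)$ and $\delta=\min\{1/2,\xi^{1/p}\}$, and put $f(y)=y^{g+1}r(y)$. By Lemma 4.2, the error $|f(s^2)-s^p|$ is at most $\xi$ for $\delta\le s\le1$, and at most $s^p\le\xi$ for $0\le s<\delta$. Thus $\operatorname{tr}f(AA^T)$ is within $\varepsilon/2$ of the desired sum. The identity
$$\frac{y^{g+1}}{y+z}=\sum_{i=1}^g(-z)^{g-i}y^i+(-z)^g\frac{y}{y+z}$$
expresses this trace as a linear combination of the numbers $\operatorname{tr}(AA^T)^i$ and $\operatorname{tr}(AZ_j)$. The coefficients have size $(\delta\xi)^{-O(1)}$. Each $\operatorname{tr}(AZ_j)$ involves at most $m$ entries of $Z_j$. Lemma 4.3 with a large enough constant $a$ completes the proof. ∎

## 5 Optimality of the running time

The *$k$-cycle hypothesis* [LVW18, AHR+19] asserts that for every $c>0$ there is a $k\ge3$ for which no randomized algorithm detects a directed $k$-cycle in an $m$-edge graph in time $O(m^{2-c})$.

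**Theorem 5.1.** *Let $0<c<1$. Consider symmetric positive definite $n\times n$ matrices $A$ with $O(n)$ nonzero entries, each of $O(\log n)$ bits, and condition number at most $2$. Suppose that for every fixed $a$, one can compute $\det A$ to relative error $n^{-a}$ in randomized time $O(n^{2-c})$. Then the $k$-cycle hypothesis is false. The same conclusion holds if one can compute $\operatorname{tr}A^{-1}$ to additive error $n^{-a}$ in this time.*

*Proof.* Fix $k\ge3$ and a directed graph with $m$ edges and no isolated vertices. As in [AYZ95], color the vertices randomly by $\mathbb Z/k$, and keep only the edges that go from a color $i$ to the color $i+1$. A given $k$-cycle survives with probability at least $k^{-k}$. So it suffices to handle a constant number of such layered graphs.

If $k$ is even, subdivide all edges between one pair of consecutive layers and replace $k$ by $k+1$. We may thus assume that $k$ is odd. Add isolated vertices so that the number of vertices is a power of two $n=\Theta(m)$.

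Let $W$ be the adjacency matrix of the underlying undirected graph, and let $N$ be the number of directed $k$-cycles. In a closed walk of odd length $j$, the number of forward steps minus the number of backward steps is an odd multiple of $k$. Hence $j\ge k$. Equality holds exactly when the walk traverses a directed $k$-cycle forwards or backwards. Therefore
$$\operatorname{tr}W^j=0\ \text{ for odd }j<k,\qquad\operatorname{tr}W^k=2kN .$$

Put $t=n^{-k-2}$. Since $\|W\|\le n$, both matrices $I\pm tW$ belong to the class in the statement, and
$$\sum_{j\ge k+2}t^j\,|\operatorname{tr}W^j|\le2n(tn)^{k+2}=2t^kn^{-k-1}.$$
Expanding in powers of $t$, the even terms cancel and we get
$$\ln\det(I+tW)-\ln\det(I-tW)=t^k\,(4N+o(1)),$$
$$\operatorname{tr}(I-tW)^{-1}-\operatorname{tr}(I+tW)^{-1}=t^k\,(4kN+o(1)).$$
Two evaluations with accuracy $t^k/10$ thus decide whether $N=0$. This accuracy is inverse polynomial for fixed $k$, and taking medians makes the error probability an arbitrarily small constant. We obtain an $O(m^{2-c})$ algorithm for every $k$. ∎

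## 6 Low-rank perturbations for other problems in sparse linear algebra

We close with two problems that our method does not solve in $\widetilde O(mn)$ time.

### 6.1 Counting eigenvalues of nonsymmetric matrices

Theorem 4.1(a) needs few shifts because a real spectrum can approach the line $x+i\mathbb R$ only near the point $x$. This allows the shifts to be spaced geometrically. The spectrum of a nonsymmetric matrix can lie close to a long segment of that line. Our quadrature therefore does not give a fast count of the eigenvalues in a half-plane.

### 6.2 Exact determinants

Theorem 3.1 is exact for $A+E$, but not for $A$. The determinant of a sparse matrix with small integer entries can have $\Omega(n)$ bits. Recovering it by rounding would need $L=\Omega(n)$, which gives cubic time.

The obstacle is the perturbation (1). The effect of a low-rank perturbation can be undone exactly with a few solves. The perturbation that makes $B$ congruent to the identity has full rank, and we know of no comparable way to undo it.

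**Open Problem 6.1.** Can the exact determinant of an $n\times n$ matrix with $O(n)$ nonzero entries, all equal to $\pm1$, be computed in $n^{2+o(1)}$ bit operations?
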